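\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\mnn}{\mathcal{M}_{nn}}
\newcommand{\prob}{\mathcal{P}}
\newcommand{\bP}{{\bf P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\pos}{pos}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Remark}[theorem]{Remark}
\newtheorem{definition}{Definition}[section]

\title{Nearly Optimal Mixing Times of Weakly Monotone\\ Biased Permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The nearest neighbor transposition chain $\mnn$ on $S_n$ repeatedly picks two
adjacent elements $i$ and $j$ and places $i$ first with probability $p_{i,j}$.
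Fill conjectured that it is rapidly mixing when the $p_{i,j}$ are positively
biased and monotone. Bhakta, Miracle, Randall and Streib proved bounds of
$O(n^8\log n)$ and $O(n^9\log n)$ for two classes of inputs that satisfy a
one-sided condition called weak monotonicity. Greaves and Zhu recently proved
the sharp bound on the spectral gap, which gives mixing time $O(n^5)$ when the
$p_{i,j}$ are bounded away from $1$. We prove that the mixing time is
$O(n^3\log^2 n)$ for every weakly monotone input, with an absolute constant and
with no assumption that the $p_{i,j}$ avoid $1/2$ or $1$. The unbiased chain
needs $\Theta(n^3\log n)$ steps, so this determines the worst case up to one
logarithmic factor. We also show that when the $p_{i,j}$ are at most $2/3$, the
worst inverse log-Sobolev constant has order $n^4$, and that convergence in
relative pointwise distance can take $\Omega(n^4)$ steps.
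\end{abstract}

\section{Introduction}

Exchanging neighbors at random is among the simplest ways to generate a random
permutation. When both orders of the chosen pair are equally likely, Wilson
\cite{wilson} proved that the resulting chain $\mnn$ mixes in
$\Theta(n^3\log n)$ steps. When the pair is sorted with a fixed probability
$p>1/2$, Benjamini et al.\ \cite{BBHM} proved that it mixes in $\Theta(n^2)$
steps. Both arguments use the fact that the positions of the $k$ smallest
elements form a Markov chain of their own.

This fact fails when the bias depends on the pair. In that setting the input is
a set $\bP=\{p_{i,j}\}$, and $i$ is placed before $j$ with probability
$p_{i,j}=1-p_{j,i}$. Fill \cite{fill} came to this chain from the Move-Ahead-One
rule for self-organizing lists. If the records have request frequencies
$s_1\ge\dots\ge s_n>0$, that rule has the same stationary distribution as the
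``gladiator'' chain $p_{i,j}=s_i/(s_i+s_j)$. Fill considered all
\emph{monotone} inputs, for which $p_{i,j}$ is at least $1/2$, nondecreasing in
$j$ and nonincreasing in $i$ on the range $i<j$. He conjectured that among them
the unbiased input has the smallest spectral gap.

Bhakta, Miracle, Randall and Streib \cite{BMRS} showed that the condition
$p_{i,j}\ge1/2$ alone allows exponential mixing time. They called $\bP$
\emph{weakly monotone} if it also satisfies one of the two monotonicity
conditions, and they proved rapid mixing for two weakly monotone classes. Their
bounds are $O(n^8\log(n/\epsilon))$ for ``Choose Your Weapon,'' where $p_{i,j}$
depends only on the smaller index, and $O(n^9\log(n/\epsilon))$ for weakly
monotone ``League Hierarchies,'' where $p_{i,j}$ is read from a binary tree.
Both require the $p_{i,j}$ to be bounded away from $1$. Later work treated
inputs whose elements fall into classes \cite{HW,MS,MSS}. Gheissari, Lee and
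Vigoda \cite{GLV} proved a $\Theta(n^2)$ bound, without monotonicity, when every
$p_{i,j}$ with $i<j$ exceeds $1/2$ by a fixed constant.

Greaves and Zhu \cite{GZ} then proved Fill's conjecture: the spectral gap is at
least $(1-\cos(\pi/n))/(n-1)$. See \cite{GZ,JM} for the cases of equality. Their
general estimate involves only triples of elements, and it gives the same bound
for weakly monotone inputs. However, the gap does not determine the mixing time.
It gives $O(n^3\log(1/\pi_*))$, where $\pi_*$ is the smallest stationary
probability. This is $O(n^5)$ when the $p_{i,j}$ are bounded away from $1$, it
grows as they approach $1$, and it is never smaller than order $n^4\log n$,
because $\pi_*\le1/n!$. To our knowledge no better bound was known for general
monotone inputs, or even for the general gladiator chain.

\vskip.1in
\underbar{\bf Our results:} \
We prove that for every weakly monotone $\bP$ the mixing time of $\mnn$
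satisfies
\[
\tau(\epsilon)=O\big(n^3\log n\,\log(n/\epsilon)\big)
\]
(Theorem~\ref{main}). The implied constant is absolute. The $p_{i,j}$ may depend
on $n$ in any way and may equal $1/2$ or $1$. The theorem covers Fill's whole
class, including the gladiator chain with arbitrary strengths, and both classes
for which \cite{BMRS} bounds the mixing time of $\mnn$. By Wilson's lower bound
for the unbiased chain, the exponent $3$ is optimal. We do not know whether the
second logarithm is needed.

In addition, we show that the inverse log-Sobolev constant is $O(n^4)$ for
weakly monotone inputs bounded away from $1$. We give a monotone input with
$p_{i,j}\in\{1/2,2/3\}$ for $i<j$ on which this is tight
(Theorem~\ref{slow}). On that input $\mnn$ needs $\Omega(n^4)$ steps to converge
in relative pointwise distance. So the main theorem cannot be deduced from the
ordinary log-Sobolev constant, and it does not extend to that stronger distance.

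\vskip.1in
\underbar{\bf Techniques:} \
We charge each inversion to its larger element and call the total charge of an
element its \emph{load}. The first step is a log-Sobolev inequality in which
each permutation is weighted by its largest load plus $O(\log n)$. We reveal the
permutation from left to right, as in the martingale method of Lu and Yau
\cite{LY}, and compare the entropy revealed at one position with the entropy
revealed at the next. The comparison is repeated up to $n$ times, so it must
lose no multiplicative factor. The main new fact is that a symmetrized form of
the joint law of the first two elements has only one positive eigenvalue. We
prove this by an induction in the style of Oppenheim's trickle-down theorem
\cite{opp}. The induction reduces to three elements, as do the spectral
arguments of \cite{GZ} and of Leake, Lindberg and Oveis Gharan \cite{LLO}, and
there weak monotonicity gives the required sign. The passage from one positive
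eigenvalue to an entropy inequality follows \cite{CGM,AJKPV}.

The second step shows that all loads are $O(\log n)$ after $O(n^3\log^2n)$
steps, from any start. We construct a function of the permutation whose
expectation is a subsolution of the discrete heat equation. The construction
uses Wilson's sine weights \cite{wilson} and an exponential of a height
function, a device familiar from the constant bias case \cite{GPR,LP,LL}. Our
heights are weighted by the biases, and we treat the scales of the biases one
at a time. Once the loads are small, the weighted inequality makes entropy decay
at rate $\Omega(1/(n^3\log n))$. The plan of a burn-in followed by a log-Sobolev
estimate on typical states is also used in \cite{GLV}. There the typical states
keep every element near its sorted position, which need not be so for our inputs.

\section{Preliminaries}

Let $n\ge2$, and write $\sigma\in S_n$ as the list
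$(\sigma(1),\dots,\sigma(n))$. For $r\in[n-1]$, let $\sigma^r$ be $\sigma$ with
the entries in positions $r$ and $r+1$ exchanged. The input $\bP$ consists of
numbers $1/2\le p_{i,j}\le1$ for $i<j$, and $p_{j,i}=1-p_{i,j}$.

\vspace{.1in}\noindent{\bf The Nearest Neighbor Markov chain $\mnn$}

\vspace{.05in}\noindent{\tt From the current permutation $\sigma_t$:
\begin{itemize}
\item Draw $r$ uniformly from $[n-1]$.
\item Set $\sigma_{t+1}=\sigma_t^r$ with probability
$p_{\sigma_t(r+1),\sigma_t(r)}$, and $\sigma_{t+1}=\sigma_t$ otherwise.
\end{itemize}}

\noindent Let $\prob$ be the transition matrix. It is reversible with respect to
$\pi(\sigma)\propto\prod_{r<s}p_{\sigma(r),\sigma(s)}$. This is the only
stationary distribution, since the sorted permutation can be reached from every
state.

\begin{definition}[\cite{BMRS}]
The input $\bP$ is \emph{weakly monotone} if at least one of the following
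holds, and \emph{monotone} if both do:
\begin{enumerate}
\item $p_{i,j}\le p_{i,j+1}$ whenever $1\le i<j<n$;
\item $p_{i,j}\le p_{i-1,j}$ whenever $1<i<j\le n$.
\end{enumerate}
\end{definition}

Reversing the list and replacing each label $i$ by $n+1-i$ turns $\mnn$ into the
chain with input $p'_{i,j}=p_{n+1-j,\,n+1-i}$. This exchanges the two
conditions, so \emph{we assume throughout that condition 1 holds.}

\subsection{Weights and loads}

Except in the last part of the proof of Theorem~\ref{main}, we also assume that
every $p_{i,j}<1$. For $a<b$ put $w_{a,b}=\ln(p_{a,b}/p_{b,a})$, and let
$w_{\max}$ be the largest of these numbers. They are nonnegative, and
\begin{equation}\label{wm}
w_{a,b}\le w_{a,c}\qquad\text{for all }a<b<c.
\end{equation}
The \emph{load} of an element $a$, and the largest load, are
\[
\ell_a(\sigma)=\sum_{b<a:\ b\text{ is after }a\text{ in }\sigma}w_{b,a},
\qquad \ell(\sigma)=\max_a\ell_a(\sigma).
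\]
Then $\pi(\sigma)$ is proportional to the \emph{weight}
$\exp(-\sum_a\ell_a(\sigma))$.

For $R\subseteq[n]$, the same formula assigns a weight to each ordering of $R$.
Let $Z_R$ be the total weight and $\pi_R$ the resulting distribution. Under
$\pi_R$, given that the first $k$ positions hold the set $Q$, the orderings of
$Q$ and $R\setminus Q$ are independent with laws $\pi_Q$ and
$\pi_{R\setminus Q}$. Indeed, the inversions between the two sets are then
fixed.

An element $a\in R$ can be inserted into an ordering of $R\setminus\{a\}$ in
$|R|$ ways, and none of them increases the weight. Hence
$Z_R\le nZ_{R\setminus\{a\}}$, and
\begin{equation}\label{first}
\pi_R(\sigma(1)=a)
=\frac{Z_{R\setminus\{a\}}}{Z_R}\exp\Big(-\sum_{b\in R,\ b<a}w_{b,a}\Big)
\ \ge\ \frac1n\exp\Big(-\sum_{b\in R,\ b<a}w_{b,a}\Big).
\end{equation}

\subsection{Convergence rates and entropy}

For $0<\epsilon<1$, the \emph{mixing time} $\tau(\epsilon)$ is the least $t$
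such that $\|\prob^t(\sigma,\cdot)-\pi\|_{tv}\le\epsilon$ for every
$\sigma\in S_n$, including any $\sigma$ of stationary probability zero. Let
$\bar d(t)=\max_{\sigma,\sigma'}\|\prob^t(\sigma,\cdot)-\prob^t(\sigma',\cdot)\|_{tv}$.
It is standard \cite[Chapter 4]{LPW} that
\begin{equation}\label{submult}
\|\prob^{kt}(\sigma,\cdot)-\pi\|_{tv}\le\bar d(t)^k
\qquad\text{for all }\sigma\text{ and all integers }k\ge1.
\end{equation}

The relative entropy of two distributions on a finite set is
$D(\nu\|\rho)=\sum_x\nu(x)\ln(\nu(x)/\rho(x))$. Here and in similar sums, a
term whose first factor is zero is taken to be zero. Relative entropy does not
increase when the same random map is applied to $\nu$ and $\rho$, and Pinsker's
inequality says that $\|\nu-\rho\|_{tv}^2\le D(\nu\|\rho)/2$. By Jensen's
inequality, if $G\ge0$ is positive on the support of $\nu$, then
\begin{equation}\label{variational}
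\E_\nu[\ln G]\le D(\nu\|\rho)+\ln\E_\rho[G].
\end{equation}

For functions $f\ge0$ and $g$ on $S_n$, let
\[
\Ent(f)=\E_\pi\Big[f\ln\frac{f}{\E_\pi f}\Big],\qquad
\cE(g)=\langle g,(I-\prob)g\rangle_\pi
=\frac12\sum_{\sigma,\sigma'}\pi(\sigma)\prob(\sigma,\sigma')\big(g(\sigma)-g(\sigma')\big)^2 .
\]
The \emph{inverse log-Sobolev constant} $C_{LS}$ is the least $C$ such that
$\Ent(f)\le C\,\cE(\sqrt f)$ for all $f\ge0$.

Finally, $\prob=\frac1{n-1}\sum_r\prob_r$, where $\prob_r$ is the update at
positions $r$ and $r+1$. On functions, $\prob_r$ is conditional expectation
under $\pi$ given the pair $\{\sigma,\sigma^r\}$. It is therefore an orthogonal
projection in $L^2(\pi)$, and $\prob$ is positive semidefinite.

\section{A Weighted Log-Sobolev Inequality}\label{lsiSec}

For $f\ge0$ define
\[
\Gamma_f(\sigma)=\sum_{r=1}^{n-1}\min\{\pi(\sigma),\pi(\sigma^r)\}
\Big(\sqrt{f(\sigma)}-\sqrt{f(\sigma^r)}\Big)^2 .
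\]
Since
$(n-1)\pi(\sigma)\prob(\sigma,\sigma^r)=\frac{\pi(\sigma)\pi(\sigma^r)}{\pi(\sigma)+\pi(\sigma^r)}
\ge\frac12\min\{\pi(\sigma),\pi(\sigma^r)\}$, we have
\begin{equation}\label{gamma}
\sum_\sigma\Gamma_f(\sigma)\le4n\,\cE(\sqrt f).
\end{equation}
The goal of this section is the following inequality.

\begin{theorem}\label{wlsi}
For every $f:S_n\to[0,\infty)$,
\[
\Ent(f)\le4n^2\sum_{\sigma}\big(2+\ln n+\ell(\sigma)\big)\,\Gamma_f(\sigma).
\]
In particular, $C_{LS}\le16n^3(2+\ln n+nw_{\max})$.
\end{theorem}

The proof uses two lemmas about the first two elements of a random ordering.
Fix $R\subseteq[n]$ with $|R|\ge2$. For distinct $a,b\in R$ let
\[
\mu(a)=\pi_R(\sigma(1)=a),\qquad \mu(a,b)=\pi_R(\sigma(1)=a,\ \sigma(2)=b).
\]
Put $\alpha(a,b)=e^{-w_{a,b}}$ if $a<b$, and $\alpha(a,b)=1$ if $a>b$. For $a<b$
we have $\mu(b,a)=e^{-w_{a,b}}\mu(a,b)$, so
\[
W(a,b):=\alpha(a,b)\mu(a,b)=\min\{\mu(a,b),\mu(b,a)\}
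\]
is symmetric and positive. Define also
$W(a,a)=\mu(a)-\sum_{b\ne a}W(a,b)\ge0$. Then $W$ is a symmetric probability
distribution on $R\times R$, and both of its marginals are $\mu(\cdot)$. The
first lemma says that the matrix $W$ has only one positive eigenvalue.

\begin{lemma}\label{oneeig}
For every $\phi:R\to\mathbb R$,
\[
\sum_{a,b\in R}W(a,b)\phi(a)\phi(b)\le\Big(\sum_{a\in R}\mu(a)\phi(a)\Big)^2 .
\]
\end{lemma}

\begin{proof}
Let $(X_1,X_2,\dots)$ have law $\pi_R$. The left side equals
$\E[\phi(X_1)^2]-\sum_{a<b}W(a,b)(\phi(a)-\phi(b))^2$, and $W(a,b)=\mu(b,a)$ for
$a<b$. So the lemma is equivalent to
\begin{equation}\label{poincare}
\Var\phi(X_1)\le\E\big[(\phi(X_1)-\phi(X_2))^2\,\one_{X_1>X_2}\big].
\end{equation}
We prove this by induction on $|R|$. If $R=\{a<b\}$, the two sides are
$p_{a,b}p_{b,a}(\phi(a)-\phi(b))^2$ and $p_{b,a}(\phi(a)-\phi(b))^2$.

Let $|R|\ge3$. Put $\psi(a,b)=\alpha(a,b)(\phi(a)-\phi(b))$, and define
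\[
\Delta\phi(a)=\frac1{\mu(a)}\sum_{b\ne a}W(a,b)\big(\phi(a)-\phi(b)\big)
=\E[\psi(X_1,X_2)\mid X_1=a].
\]
The operator $\Delta$ is self-adjoint and positive semidefinite on $L^2(\mu)$,
and its kernel consists of the constants. The right side of \eqref{poincare} is
\[
\langle\phi,\Delta\phi\rangle_\mu=\E\big[\psi(X_1,X_2)^2\,\one_{X_1>X_2}\big].
\]
It suffices to show that $\|\Delta\phi\|_\mu^2\ge\langle\phi,\Delta\phi\rangle_\mu$
for all $\phi$. Then every nonzero eigenvalue of $\Delta$ is at least $1$, which
is \eqref{poincare}.

Given $X_1=a$, the rest of the list has law $\pi_{R\setminus\{a\}}$. We apply the
induction hypothesis to $\psi(a,\cdot)$ for each $a$ and obtain
\begin{align*}
\|\Delta\phi\|_\mu^2
&=\E[\psi(X_1,X_2)^2]-\E\big[\Var(\psi(X_1,X_2)\mid X_1)\big]\\
&\ge\E[\psi(X_1,X_2)^2]-\E\big[(\psi(X_1,X_2)-\psi(X_1,X_3))^2\,\one_{X_2>X_3}\big].
\end{align*}
Hence $\|\Delta\phi\|_\mu^2-\langle\phi,\Delta\phi\rangle_\mu\ge\E[G]$, where
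\[
G=\psi(X_1,X_2)^2\,\one_{X_1<X_2}-\big(\psi(X_1,X_2)-\psi(X_1,X_3)\big)^2\,\one_{X_2>X_3}.
\]

Condition on the set $\{X_1,X_2,X_3\}=\{a<b<c\}$, and write
\[
x=e^{-w_{a,b}},\quad y=e^{-w_{b,c}},\quad z=e^{-w_{a,c}},\quad
u=\phi(a)-\phi(b),\quad v=\phi(b)-\phi(c).
\]
The six orders have the following weights and values of $G$.
\[
\begin{array}{c|c|l}
X_1X_2X_3&\text{weight}&G\\ \hline
abc&1&x^2u^2\\
acb&y&z^2(u+v)^2-\big(z(u+v)-xu\big)^2\\
bac&x&0\\
bca&xz&y^2v^2-(yv+u)^2\\
cab&yz&0\\
cba&xyz&-u^2
\end{array}
\]
The conditional mean of $G$ is thus a positive multiple of
\[
x^2u^2+y\big(2xzu(u+v)-x^2u^2\big)-xz\big(2yuv+u^2\big)-xyzu^2
\ =\ x(1-y)(x-z)\,u^2 .
\]
This is nonnegative, because $y\le1$ and, by \eqref{wm}, $z\le x$. So
$\E[G]\ge0$, as required.
\end{proof}

The second lemma compares the entropy carried by the first element with the
entropy carried by the second. The error is additive, and it involves only the
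exchange of these two elements.

\begin{lemma}\label{twoentropy}
Let $h\ge0$ be a function on ordered pairs of distinct elements of $R$. Put
$h_1(a)=\sum_{b\ne a}\mu(a,b)h(a,b)/\mu(a)$ and $h_0=\sum_a\mu(a)h_1(a)$, and let
\begin{gather*}
k_1=\sum_a\mu(a)h_1(a)\ln\frac{h_1(a)}{h_0},\qquad
k_2=\sum_{a\ne b}\mu(a,b)h(a,b)\ln\frac{h(a,b)}{h_1(a)},\\
d=\sum_{a\ne b}\Big(2+\ln\frac1{\mu(a)}\Big)W(a,b)\Big(\sqrt{h(a,b)}-\sqrt{h(b,a)}\Big)^2,
\end{gather*}
where the last two sums are over ordered pairs. Then
$\sqrt{k_1}\le\sqrt{k_2}+\sqrt{8d}$.
\end{lemma}

\begin{proof}
All three quantities are nonnegative and scale linearly with $h$, so we may
assume $h_0=1$. Then $h(a,b)\mu(a,b)$ is a distribution on pairs, and its
relative entropy with respect to $\mu(a,b)$ is $k_1+k_2$.

Consider the random map that keeps a pair $(a,b)$ with probability $\alpha(a,b)$
and otherwise replaces it by $(a,a)$. It sends $\mu(\cdot,\cdot)$ to $W$. It
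sends $h\mu$ to a distribution $\nu$ with $\nu(a,b)=h(a,b)W(a,b)$ for $a\ne b$.
Therefore $D(\nu\|W)\le k_1+k_2$. The first marginal of $\nu$ has density $h_1$
with respect to $\mu(\cdot)$. Let $h'$ be the density of the second marginal,
and put
\[
\bar h=\frac{h_1+h'}2,\qquad \bar k=\sum_a\mu(a)\bar h(a)\ln\bar h(a).
\]
The function $G(a,b)=\bar h(a)\bar h(b)$ is positive on the support of $\nu$, and
$\E_\nu[\ln G]=2\bar k$. By Lemma~\ref{oneeig}, $\E_W[G]\le1$. So
\eqref{variational} gives
\begin{equation}\label{half}
\bar k\le\frac{k_1+k_2}2 .
\end{equation}

Next we compare $\bar k$ with $k_1$. With $\Phi(t)=t\ln t-t+1\ge0$, the numbers
$\sqrt{k_1}$ and $\sqrt{\bar k}$ are the $L^2(\mu)$ norms of $\sqrt{\Phi(h_1)}$
and $\sqrt{\Phi(\bar h)}$. Both $h_1(a)$ and $\bar h(a)$ lie in $[0,1/\mu(a)]$.
The triangle inequality and Lemma~\ref{lipschitz}, a calculus estimate proved in
Section~\ref{entropySec}, give $\sqrt{k_1}\le\sqrt{\bar k}+\delta$, where
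\[
\delta^2=\sum_a\Big(2+\ln\frac1{\mu(a)}\Big)\mu(a)\Big(\sqrt{h_1(a)}-\sqrt{\bar h(a)}\Big)^2 .
\]
By the convexity of $t\mapsto(\sqrt s-\sqrt t)^2$, and then the triangle
inequality in Euclidean space,
\begin{align*}
\mu(a)\Big(\sqrt{h_1(a)}-\sqrt{\bar h(a)}\Big)^2
&\le\frac12\,\mu(a)\Big(\sqrt{h_1(a)}-\sqrt{h'(a)}\Big)^2\\
&=\frac12\bigg(\Big(\sum_b\nu(a,b)\Big)^{1/2}-\Big(\sum_b\nu(b,a)\Big)^{1/2}\bigg)^2\\
&\le\frac12\sum_{b\ne a}W(a,b)\Big(\sqrt{h(a,b)}-\sqrt{h(b,a)}\Big)^2 .
\end{align*}
Thus $\delta^2\le d/2$.

If $k_1\le k_2$ there is nothing to prove. Otherwise let
$m=\sqrt{(k_1+k_2)/2}\le\sqrt{k_1}$. By \eqref{half},
\[
\delta\ \ge\ \sqrt{k_1}-m\ =\ \frac{k_1-k_2}{2(\sqrt{k_1}+m)}
\ \ge\ \frac{k_1-k_2}{4\sqrt{k_1}}\ \ge\ \frac{\sqrt{k_1}-\sqrt{k_2}}4 .
\]
Hence $\sqrt{k_1}-\sqrt{k_2}\le4\delta\le\sqrt{8d}$.
\end{proof}

We now apply this lemma at every position.

\begin{proof}[Proof of Theorem~\ref{wlsi}]
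Let $f_r=\E_\pi[f\mid\sigma(1),\dots,\sigma(r)]$ for $0\le r\le n$, and for
$r\ge1$ let
\[
K_r=\E_\pi\Big[f_r\ln\frac{f_r}{f_{r-1}}\Big]
=\E_\pi[f_r\ln f_r]-\E_\pi[f_{r-1}\ln f_{r-1}].
\]
Since $f_{n-1}=f_n=f$, we have $K_n=0$ and $\Ent(f)=\sum_{r=1}^{n-1}K_r$.

Fix $r\in[n-1]$. Let $\omega$ be a prefix of length $r-1$, let $\pi(\omega)$ be
its probability, and let $R$ be the set of elements not in $\omega$. Apply
Lemma~\ref{twoentropy} to $R$ and $h(a,b)=f_{r+1}(\omega,a,b)$, and call the
resulting quantities $k_1(\omega)$, $k_2(\omega)$ and $d(\omega)$. The averages
of the first two over $\omega$ are $K_r$ and $K_{r+1}$. By Minkowski's
inequality,
\begin{equation}\label{step}
\sqrt{K_r}\le\sqrt{K_{r+1}}+\sqrt{8D_r},\qquad\text{where }
D_r=\sum_\omega\pi(\omega)d(\omega).
\end{equation}

To bound $D_r$, write a permutation as $\sigma=(\omega,a,b,\xi)$, and let
$Q=R\setminus\{a,b\}$. The numbers $\sqrt{h(a,b)}$ and $\sqrt{h(b,a)}$ are the
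norms of $\sqrt{f(\omega,a,b,\cdot)}$ and $\sqrt{f(\omega,b,a,\cdot)}$ in the
same space $L^2(\pi_Q)$. Hence
\[
\Big(\sqrt{h(a,b)}-\sqrt{h(b,a)}\Big)^2
\le\sum_\xi\pi_Q(\xi)\Big(\sqrt{f(\sigma)}-\sqrt{f(\sigma^r)}\Big)^2 .
\]
Moreover, $\pi(\omega)W(a,b)\pi_Q(\xi)=\min\{\pi(\sigma),\pi(\sigma^r)\}$, and
\eqref{first} gives $\ln(1/\mu(a))\le\ln n+\ell_a(\sigma)$. Summing over
$\omega$, $a$, $b$ and $r$, we get
\[
\sum_{r=1}^{n-1}D_r\le\sum_\sigma\big(2+\ln n+\ell(\sigma)\big)\Gamma_f(\sigma).
\]

Iterating \eqref{step} and using the Cauchy--Schwarz inequality,
\[
K_r\le\Big(\sum_{s=r}^{n-1}\sqrt{8D_s}\Big)^2\le8(n-r)\sum_{s=1}^{n-1}D_s .
\]
Since $\sum_r8(n-r)\le4n^2$, the first claim follows. The bound on $C_{LS}$
follows from \eqref{gamma} and $\ell\le nw_{\max}$.
\end{proof}

\section{Shedding the Loads}\label{burnSec}

A load can have order $n$ even when the biases are bounded, so
Theorem~\ref{wlsi} alone loses a factor of $n$. In this section we show that
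$\mnn$ soon leaves the states with large loads.

\begin{theorem}\label{burnin}
Suppose $w_{\max}\le n$. Let $T=\lceil15n^3\ln n\rceil$ and
$J=\lceil2\log_2n\rceil$. For every $\sigma_0$ and every $t\ge JT$,
\[
\Pr[\ell(\sigma_t)>30\ln n]\le2Jn^{-11}.
\]
\end{theorem}

We work with capped loads and raise the cap gradually. For $M>0$, define
$\ell^M_a$ and $\ell^M$ like $\ell_a$ and $\ell$, with $\min\{w_{b,a},M\}$ in
place of $w_{b,a}$. The chain itself is unchanged.

Fix $M$ and an element $a$. Put $v(b)=\min\{w_{b,a},M\}$ for $b<a$, and $v(b)=0$
for $b\ge a$. For $0\le r\le n$ define
\[
N_r(\sigma)=|\{s\le r:\sigma(s)\ge a\}|,\qquad
H_r(\sigma)=\sum_{s>r}v(\sigma(s)),\qquad
F_r=N_r\,e^{H_r/2}.
\]
Then $F_0=0$ and $F_n\le n$. The value of $F_r$ depends only on which elements
fill the first $r$ positions, so only the update $\prob_r$ can change it.

\begin{lemma}\label{subsolution}
For every $r\in[n-1]$, we have $\prob_rF_r\le\frac12(F_{r-1}+F_{r+1})$.
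\end{lemma}

\begin{proof}
Let $b<c$ be the elements in positions $r$ and $r+1$, in either order. Write
$N=N_{r-1}$, $\beta=e^{v(b)/2}\ge1$ and $\zeta=e^{v(c)/2}\ge1$. We omit the factor
$e^{H_{r+1}/2}$, which is common to all terms, and we use
$\beta/(1+\beta^2)\le1/2$.

\vspace{.05in}\noindent\textbf{Case 1: $a\le b<c$.} Here $F_{r-1}=N$ and
$F_{r+1}=N+2$, while $F_r=N+1$ in both orders. Equality holds.

\vspace{.05in}\noindent\textbf{Case 2: $b<a\le c$.} Here $F_{r-1}=N\beta$ and
$F_{r+1}=N+1$. If $b$ is placed first then $F_r=N$. If $c$ is placed first then
$F_r$ has the larger value $(N+1)\beta$. By \eqref{wm},
$w_{b,c}\ge w_{b,a}\ge v(b)$, so $c$ is placed first with probability at most
$1/(1+\beta^2)$. Therefore
\[
\prob_rF_r\le\frac{\beta^2N+(N+1)\beta}{1+\beta^2}
=\frac{\beta}{1+\beta^2}\,(F_{r-1}+F_{r+1}).
\]

\vspace{.05in}\noindent\textbf{Case 3: $b<c<a$.} Here $F_{r-1}=N\beta\zeta$ and
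$F_{r+1}=N$. If $b$ is placed first then $F_r=N\zeta$, and otherwise
$F_r=N\beta$. Suppose that $\beta\ge\zeta$. Since $p_{b,c}\ge1/2$,
\[
\prob_rF_r\le N\,\frac{\beta+\zeta}2\le N\,\frac{\beta\zeta+1}2
=\frac{F_{r-1}+F_{r+1}}2 .
\]
Suppose instead that $\beta<\zeta$. Then $v(b)<v(c)\le M$, so $v(b)=w_{b,a}$, and
this is at least $w_{b,c}$ by \eqref{wm}. Thus $b$ is placed first with
probability at most $\beta^2/(1+\beta^2)$, and
\[
\prob_rF_r\le\frac{\beta^2N\zeta+N\beta}{1+\beta^2}
=\frac{\beta}{1+\beta^2}\,(F_{r-1}+F_{r+1}). \qedhere
\]
\end{proof}

\begin{lemma}\label{moment}
For every $M>0$, every starting state $\sigma_0$ and every $t\ge0$,
\[
\E\big[e^{\ell^M(\sigma_t)/2}\big]\le n^4\Big(1+e^{\ell^M(\sigma_0)/2-2t/n^3}\Big).
\]
\end{lemma}

\begin{proof}
Fix $a$, and let $V=\sum_{r=1}^{n-1}\sin(\pi r/n)F_r$. (Inside trigonometric
functions, $\pi$ is the usual constant.) Let $\gamma=(1-\cos(\pi/n))/(n-1)$, so
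that $2/n^3\le\gamma\le1$. By Lemma~\ref{subsolution} and summation by parts,
\begin{align*}
\prob V-V&\le\frac1{n-1}\sum_{r=1}^{n-1}\sin(\pi r/n)\Big(\frac{F_{r-1}+F_{r+1}}2-F_r\Big)\\
&=-\gamma V+\frac{\sin(\pi/n)}{2(n-1)}F_n
\ =\ -\gamma V+\gamma\,\frac{F_n}2\cot\frac{\pi}{2n}
\ \le\ -\gamma V+\gamma n^2 .
\end{align*}
It follows that $\E[V(\sigma_t)]\le n^2+e^{-2t/n^3}V(\sigma_0)$.

We now compare $V$ with the loads. If $F_r>0$, then some $c\ge a$ lies in the
first $r$ positions. Every $b<a$ beyond position $r$ comes after $c$ and has
$w_{b,a}\le w_{b,c}$, so $H_r\le\ell^M_c$. Hence $V\le n^2e^{\ell^M/2}$.

In the other direction, suppose that $a$ is in position $r<n$. Then $N_r\ge1$,
$H_r=\ell^M_a$ and $\sin(\pi r/n)\ge2/n$, so $e^{\ell^M_a/2}\le nV/2$. If $a$ is
last, its load is zero. In both cases $e^{\ell_a^M/2}\le1+nV/2$, and so
\[
\E\big[e^{\ell_a^M(\sigma_t)/2}\big]\le1+\frac{n^3}2\Big(1+e^{\ell^M(\sigma_0)/2-2t/n^3}\Big).
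\]
Summing over $a$ and using $n\le n^4/2$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{burnin}]
Let $M_k=2^k/n$. We show by induction on $k$ that
\[
\Pr\big[\ell^{M_k}(\sigma_t)>30\ln n\big]\le2kn^{-11}\qquad\text{for all }t\ge kT.
\]
For $k=0$ this holds because $\ell^{M_0}\le1$. Let $k\ge1$ and $t\ge kT$. We have
$\ell^{M_k}\le2\ell^{M_{k-1}}$, so by induction
$\ell^{M_k}(\sigma_{t-T})\le60\ln n$ except with probability $2(k-1)n^{-11}$.
Condition on such a state at time $t-T$. Since $2T/n^3\ge30\ln n$,
Lemma~\ref{moment} bounds the conditional mean of $e^{\ell^{M_k}(\sigma_t)/2}$ by
$2n^4$. By Markov's inequality, the conditional probability that
$\ell^{M_k}(\sigma_t)>30\ln n$ is at most $2n^4/n^{15}=2n^{-11}$. This completes
the induction. Finally, $M_J\ge n\ge w_{\max}$, so $\ell^{M_J}=\ell$.
\end{proof}

\section{Bounding the Mixing Time of $\mnn$}\label{mainSec}

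We can now combine Sections~\ref{lsiSec} and~\ref{burnSec}.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. For every
$n\ge2$, every weakly monotone $\bP$ with $1/2\le p_{i,j}\le1$ for $i<j$, and
every $0<\epsilon<1$, the mixing time of $\mnn$ satisfies
\[
\tau(\epsilon)\le C\,n^3\ln n\,\ln(n/\epsilon).
\]
\end{theorem}

\begin{proof}
From any state, the chain is at the sorted permutation after exactly $n^2$ steps
with probability at least $(2n)^{-n^2}$. So $\bar d(n^2)\le1-(2n)^{-n^2}$, and
\eqref{submult} proves the theorem for any bounded range of $n$. We may
therefore assume that $n$ exceeds a large absolute constant.

Suppose first that $p_{i,j}\le1-n^{-6}$ for all $i<j$, so that
$w_{\max}\le6\ln n\le n$. Fix $\sigma_0$, and let
\[
f_t=\frac{\prob^t(\sigma_0,\cdot)}{\pi},\qquad
\eta_t=\Ent(f_t)=D\big(\prob^t(\sigma_0,\cdot)\,\|\,\pi\big).
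\]
By reversibility, $f_{t+1}=\prob f_t$. A standard estimate, included below as
Lemma~\ref{drop}, then gives
\begin{equation}\label{dissipate}
\cE(\sqrt{f_t})\le\eta_t-\eta_{t+1}.
\end{equation}
In particular, $\eta_t\le\eta_0\le\ln n!+\binom n2w_{\max}\le n^3$.

Let $t\ge JT$, with $J$ and $T$ as in Theorem~\ref{burnin}, and apply
Theorem~\ref{wlsi} to $f_t$. Call $\sigma$ \emph{heavy} if
$\ell(\sigma)>36\ln n$. By \eqref{gamma} and \eqref{dissipate}, the states that
are not heavy contribute at most
\[
4n^2\cdot38\ln n\cdot4n\,\cE(\sqrt{f_t})\le608\,n^3\ln n\,(\eta_t-\eta_{t+1}).
\]
One exchange alters $\ell$ by at most $w_{\max}$. So if $\sigma$ is heavy, then
$\sigma$ and $\sigma^r$ both have $\ell>30\ln n$. The $r$th term of
$\Gamma_{f_t}(\sigma)$ is at most
$\pi(\sigma)f_t(\sigma)+\pi(\sigma^r)f_t(\sigma^r)$, and $\sigma\mapsto\sigma^r$
is a bijection. Theorem~\ref{burnin} therefore gives
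\[
\sum_{\sigma\text{ heavy}}\Gamma_{f_t}(\sigma)\le2n\Pr[\ell(\sigma_t)>30\ln n]\le4Jn^{-10}.
\]
Since $\ell\le6n\ln n$ everywhere, the heavy states contribute at most
\[
4n^2\,(2+\ln n+6n\ln n)\cdot4Jn^{-10}\le n^{-4}.
\]

With $\kappa=1/(608n^3\ln n)$, we have shown that
$\eta_t\le(\eta_t-\eta_{t+1})/\kappa+n^{-4}$. Equivalently,
\[
\eta_{t+1}-n^{-4}\le(1-\kappa)\,(\eta_t-n^{-4})\qquad\text{for all }t\ge JT.
\]
Let $t^*=JT+\lceil7\kappa^{-1}\ln n\rceil=O(n^3\ln^2n)$. Then
$\eta_{t^*}\le n^{-4}+n^{-7}\cdot n^3=2n^{-4}$, and Pinsker's inequality gives
\begin{equation}\label{bounded}
\|\prob^{t^*}(\sigma_0,\cdot)-\pi\|_{tv}\le n^{-2}.
\end{equation}

Now let $\bP$ be any weakly monotone input, possibly with entries equal to $1$.
We perturb it and couple the two chains, as Mizgerd \cite{miz} does for list
update. For $i<j$ put $\tilde p_{i,j}=\min\{p_{i,j},1-n^{-6}\}$. This input is
again weakly monotone, so \eqref{bounded} holds for its chain and its stationary
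distribution $\tilde\pi$. From a common state, one step of the two chains can be
coupled to agree except with probability $n^{-6}$. Hence the original chain
satisfies
\[
\|\prob^{t^*}(\sigma_0,\cdot)-\tilde\pi\|_{tv}\le n^{-2}+t^*n^{-6}\le\frac1{2n}
\qquad\text{for every }\sigma_0,
\]
and so $\bar d(t^*)\le1/n$. By \eqref{submult},
\[
\tau(\epsilon)\le t^*\Big\lceil\frac{\ln(1/\epsilon)}{\ln n}\Big\rceil
\le t^*\,\frac{\ln(n/\epsilon)}{\ln n}=O\big(n^3\ln n\,\ln(n/\epsilon)\big). \qedhere
\]
\end{proof}

\begin{Remark}
The gladiator input $p_{i,j}=s_i/(s_i+s_j)$ is monotone. So $\mnn$ samples the
stationary distribution of the Move-Ahead-One rule, to within $\epsilon$, in
$O(n^3\log n\log(n/\epsilon))$ steps for all positive request frequencies. The
rule itself has no such bound, since it almost never reorders records that are
almost never requested (see \cite{miz}).
\end{Remark}

\section{Slow Pointwise Convergence of $\mnn$}\label{slowSec}

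We next show that the bound on $C_{LS}$ in Theorem~\ref{wlsi} has the right
order for bounded biases. Benjamini et al.\ \cite{BBHM} observed that the
log-Sobolev constant already overestimates the mixing time for constant bias. In
our example the only bias is between the smallest and the largest elements. The
many neutral elements can keep these two groups apart for a long time, with a
probability that is tiny but far above its stationary value.

Let $n=8m$, $A=\{1,\dots,m\}$ and $B=\{7m+1,\dots,8m\}$. For $i<j$ put
\[
p_{i,j}=\begin{cases}2/3&\text{if }i\in A\text{ and }j\in B,\\
1/2&\text{otherwise.}\end{cases}
\]
This input is monotone.

\begin{theorem}\label{slow}
For this input, $C_{LS}\ge18m^4\ln2$, and hence $C_{LS}=\Theta(n^4)$. Moreover,
if $\prob^t(\sigma,\sigma')\le2\pi(\sigma')$ for all $\sigma$ and $\sigma'$, then
$t\ge9m^2(m^2-1)\ln2$.
\end{theorem}

\begin{proof}
Let $S$ be the set of permutations with all of $B$ in the first $4m$ positions
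and all of $A$ in the last $4m$. Each of them has weight $2^{-m^2}$, and its
reversal has weight $1$. So $\pi$ is constant on $S$, and $\pi(S)\le2^{-m^2}$.
Write $\pos(i)$ for the position of $i$ in $\sigma$ and $x_+=\max\{x,0\}$, and
define
\[
g(\sigma)=\prod_{b\in B}\big(4m-\pos(b)\big)_+\ \prod_{a\in A}\big(\pos(a)-4m-1\big)_+ .
\]
If $g(\sigma)>0$, then $\sigma$ and all its neighbors $\sigma^r$ lie in $S$.

Let $e_k$ be the $k$th elementary symmetric polynomial in the numbers
$0^2,1^2,\dots,(4m-1)^2$. Within $S$, every choice of the two position sets of
$A$ and $B$ has the same probability $q$. Hence $\E_\pi[g^2]=qe_m^2$.

A transition that changes $g$ exchanges an element of $A\cup B$ with a neutral
element inside one half of the list. It has probability $1/(2(n-1))$, and it
changes one factor of $g$ by $1$. There are $2(4m-1)$ places for such an
exchange. For each place, the sum of $\pi(\sigma)(g(\sigma)-g(\sigma^r))^2$ over
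the unordered pairs $\{\sigma,\sigma^r\}$ is at most $qe_{m-1}e_m$. Thus
\[
\cE(g)\le\frac{2(4m-1)}{2(n-1)}\,qe_{m-1}e_m\le\frac12\,qe_{m-1}e_m .
\]
A subset of $\{0,\dots,4m-1\}$ of size $m-1$ omits $3m+1$ numbers, so
$me_m\ge e_{m-1}\sum_{j=0}^{3m}j^2\ge9m^3e_{m-1}$. Therefore
\begin{equation}\label{rayleigh}
\cE(g)\le\frac{\E_\pi[g^2]}{18m^2}.
\end{equation}
Since $g$ vanishes outside $S$, inequality \eqref{variational} with $G=\one_S$
gives
\[
\Ent(g^2)\ge\E_\pi[g^2]\ln\frac1{\pi(S)}\ge\E_\pi[g^2]\,m^2\ln2 .
\]
This proves the lower bound on $C_{LS}$. Theorem~\ref{wlsi} gives the upper
bound.

The eigenvalues of $\prob$ lie in $[0,1]$, so Jensen's inequality and
\eqref{rayleigh} give
\[
\langle g,\prob^tg\rangle_\pi\ge\Big(1-\frac1{18m^2}\Big)^t\,\E_\pi[g^2]
\ge e^{-t/(9m^2)}\,\E_\pi[g^2].
\]
If $\prob^t(\sigma,\sigma')\le2\pi(\sigma')$ for all $\sigma$ and $\sigma'$, then
also
\[
\langle g,\prob^tg\rangle_\pi\le2(\E_\pi g)^2\le2\pi(S)\,\E_\pi[g^2]\le2^{1-m^2}\,\E_\pi[g^2].
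\]
Comparing the two bounds proves the last claim.
\end{proof}

\section{Two Entropy Estimates}\label{entropySec}

It remains to prove two elementary estimates of a standard kind. The first was
used in Lemma~\ref{twoentropy}. Recall that $\Phi(t)=t\ln t-t+1$.

\begin{lemma}\label{lipschitz}
If $L\ge1$ and $s,t\in[0,L]$, then
$\big(\sqrt{\Phi(s)}-\sqrt{\Phi(t)}\big)^2\le(2+\ln L)\big(\sqrt s-\sqrt t\big)^2$.
\end{lemma}

\begin{proof}
The function $x\mapsto\sqrt{\Phi(x^2)}$ is continuous on $[0,\infty)$. For
$x\notin\{0,1\}$ the square of its derivative is $t\ln^2t/\Phi(t)$, where
$t=x^2$. So it suffices to show that
\[
t\ln^2t\le\big(2+(\ln t)_+\big)\Phi(t)\qquad\text{for all }t>0.
\]
The right side minus the left side vanishes at $t=1$. For $t\le1$ it has
derivative $-\ln^2t\le0$. For $t\ge1$ it equals $(t+1)\ln t-2(t-1)$, which has
derivative $\ln t+1/t-1\ge0$. So it is nonnegative everywhere.
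\end{proof}

The second was used in Theorem~\ref{main}.

\begin{lemma}\label{drop}
For every $f\ge0$, we have $\Ent(f)-\Ent(\prob f)\ge\cE(\sqrt f)$.
\end{lemma}

\begin{proof}
From $\ln x\ge1-1/x$ we get $f\ln(f/\prob_rf)\ge2f-2\sqrt f\sqrt{\prob_rf}$.
Since $\prob_r$ is a conditional expectation,
\begin{align*}
\Ent(f)-\Ent(\prob_rf)=\E_\pi\Big[f\ln\frac f{\prob_rf}\Big]
&\ge\E_\pi\Big[2\prob_rf-2\big(\prob_r\sqrt f\big)\sqrt{\prob_rf}\Big]\\
&\ge\E_\pi\Big[\prob_rf-\big(\prob_r\sqrt f\big)^2\Big]
=\big\langle\sqrt f,(I-\prob_r)\sqrt f\big\rangle_\pi .
\end{align*}
By convexity, $\Ent(\prob f)\le\frac1{n-1}\sum_r\Ent(\prob_rf)$. Averaging over
$r$ completes the proof.
\end{proof}

\end{document}
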